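\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Bur}{Bur}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[Arithmeticity of Jones representations]
{Arithmeticity of the unitary Jones representations of braid groups}
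\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finite index, the images of the braid group representations
attached to the quantum group of $\mathfrak{sl}_2$ at a root of unity of large order.
For every sufficiently large $r$ and every $n\geq 2r$, the image of the braid group on
$n$ strands in the unitary Jones representation at $e^{2\pi i/r}$ has finite index in
the product of the integral unitary groups of the irreducible summands. It is therefore
a cocompact arithmetic lattice of higher rank, and not a thin group.
\end{abstract}
\maketitle

\section{Introduction}

An object $X$ of a braided fusion category determines an action of the braid group $\B_n$
on $X^{\ot n}$, and one would like to know which group this produces. Etingof, Rowell and
Witherspoon \cite{ERW} proved that the group is finite for twisted doubles of finite groups,
and Green and Nikshych \cite{GN} extended this to weakly group-theoretical categories.
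A conjecture of Naidu and Rowell \cite{NR} predicts exactly when finiteness occurs; see
\cite{ABCPT,LR} for recent progress. For categories coming from quantum groups the image
is usually infinite, and the known results describe a closure of it. For the Jones
representations, the finite images were found by Jones \cite{J} and the closures of the
others by Freedman, Larsen and Wang \cite{FLW}. For the $\SO(3)$ representations of mapping
class groups at prime level, the closure and the reductions modulo unramified primes are
determined in \cite{DGS}.

The image itself preserves a hermitian form and a lattice over a ring of cyclotomic
integers, so it lies in an arithmetic group. The remaining question is:
\emph{Does the image have finite index in this arithmetic group, or is it thin?}
For closed surfaces this is \cite[Question 2.1]{Fu}; see also \cite{FP}. For the Burau
representation at an $r$th root of unity, Venkataramana \cite{Ve} proved arithmeticity
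when there are more than $2r$ strands, by producing many unipotent elements. A unitary
representation has no nontrivial unipotent elements, and the Burau representation is a
summand of the unitary Jones representation only for fewer than $r$ strands. Apart from
cases of small dimension related to triangle groups and Deligne--Mostow lattices
\cite{FK,Mc}, we know of no published answer for the unitary Jones representations with
infinite image.

We show (Theorem \ref{main}) that for all but finitely many $r$, and all $n\geq 2r$, the
image of $\B_n$ in the unitary Jones representation at $e^{2\pi i/r}$ is \emph{arithmetic}.
It contains a product of congruence subgroups, one for each irreducible summand.
Consequently, braiding gives a dense set of quantum gates with exactly zero leakage
(Corollary \ref{gates}), and the projective kernel is not generated by powers of Dehn
twists (Corollary \ref{kernel}). We do not compute the bound on $r$, and we prove nothing
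about small values such as $r=5$.

The proof has three steps. We first treat the Burau summand on fewer than $r$ strands.
Next, a symmetry of the trace of a product of two rotations gives braids that act
nontrivially on this summand and trivially on all the others. Finally, a gluing lemma
carries arithmeticity from this one summand to all of them as strands are added.

Section \ref{jones} recalls the representations, and Section \ref{arith} contains what we
need about arithmetic groups. Section \ref{burau} deals with the Burau summand. The main
theorem is stated and proved in Section \ref{mt}, and Section \ref{questions} lists some
problems that remain.

\section{Braid groups and the Jones representations}\label{jones}

In this section we fix notation and list standard facts; see \cite{J,We,FLW}.
Throughout, $r$ is a large integer and
$$
t=e^{2\pi i/r},\quad h=1-t,\quad \OO=\Z[t],\quad K=\mathbb Q(t),\quad F=K\cap\R,
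\quad d=[K:\mathbb Q].
$$
The standard generators of $\B_n$ are $\beta_1,\ldots,\beta_{n-1}$, and $\PP_n$ is the
pure braid group.

A \textbf{path} of length $n$ is a sequence $x_0=1,x_1,\ldots,x_n$ in $\{1,\ldots,r-1\}$
with $|x_i-x_{i-1}|=1$. Let $V_n^x$ be the $K$-vector space with basis the paths with
$x_n=x$. The \textbf{Jones representation} of $\B_n$ on $V_n=\bigoplus_xV_n^x$ has the
following properties.
\begin{enumerate}
\item[(J1)] Each nonzero $V_n^x$ is absolutely irreducible. It has an invariant hermitian
form over $K$, positive definite for the inclusion $K\subset\C$, in which the paths are
orthogonal.
\item[(J2)] The generator $\beta_i$ changes only $x_i$, by a matrix depending only on
$x_{i-1}$ and $x_{i+1}$. It fixes the paths with $x_{i-1}\neq x_{i+1}$. If
$x_{i-1}=x_{i+1}=x$, its diagonal entries on the paths $p_\pm$ with $x_i=x\pm1$ are
$$
a_x^+=-t^xh/(1-t^x),\qquad a_x^-=h/(1-t^x).
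$$
For $x=1$ or $r-1$, only one of $p_\pm$ exists. For other $x$, the eigenvalues on the span
of $p_\pm$ are $1$ and $-t$, and the off-diagonal entries are nonzero.
\item[(J3)] The braid $J_i=\beta_{i-1}\cdots\beta_2\beta_1^2\beta_2\cdots\beta_{i-1}$
multiplies each path by a power of $t$. Its eigenvalue on $p_-$ is $t^x$ times its
eigenvalue on $p_+$.
\end{enumerate}
By (J2), $V_{n+1}^y=V_n^{y-1}\oplus V_n^{y+1}$ as $\B_n$-modules. Up to a character of
finite order, the $V_n^x\ot\C$ are the representations associated with the standard object
of the $\SU(2)$ category of level $r-2$. The action factors through a Hecke algebra, which
is a finitely generated $\OO$-module, so $V_n^x$ contains an invariant $\OO$-lattice $L_n^x$.

The \textbf{Burau action} of $\B_n$ on $K^n$ is given by
$$
\beta_i:\ (a_i,a_{i+1})\mapsto(a_{i+1},\,ta_i+ha_{i+1}).
$$
Put $\hat a_i=t^{n-i}a_i$. The action preserves $\sum\hat a_i$ and
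\begin{equation}\label{form}
\Phi(a)=\bar h^{-1}\sum_i\hat a_i\hat a_i^*+\sum_{i<j}\hat a_i\hat a_j^*,
\end{equation}
where $*$ denotes complex conjugation (later, conjugate transpose). The reduced Burau
representation is $\Bur_n=\{a:\sum\hat a_i=0\}$, with the hermitian form $(t-t^{-1})\Phi$.
On it, $\beta_i$ is a complex reflection with \textbf{root} $(0,\ldots,1,-t,\ldots,0)$.
For $2\leq n\leq r-1$ we have $\Bur_n\cong V_n^{n-1}$.

The Gram matrix of the $n-1$ roots is tridiagonal, with entries in $\OO$. At the real place
of $F$ given by $t\mapsto e^{2\pi i\theta}$, $0<\theta<1/2$, its eigenvalues are
\begin{equation}\label{eigen}
4\cos\pi\theta\,\bigl(\cos\pi\theta+\cos(\pi j/n)\bigr),\qquad 1\leq j\leq n-1.
\end{equation}
For $n<r$, exactly $\lfloor n\theta\rfloor$ of them are negative. Let $\Sigma$ be the set
of places with $1/4<\theta<1/2$. By inclusion-exclusion, $|\Sigma|\geq d/5$ for large $r$.
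At every place of $\Sigma$, the space $\Bur_{41}$ has at least $10$ positive and $10$
negative eigenvalues. We fix one place $\nu\in\Sigma$.

\section{Arithmetic subgroups of unitary groups}\label{arith}

In this section a \textbf{space} is a finite dimensional hermitian space over $K$ that is
positive definite for $K\subset\C$. All its subspaces are nondegenerate. The \textbf{rank}
$\rk W$ of a space $W$ is $\min(p,q)$, where $(p,q)$ is its signature at $\nu$. For
$W\subset V$ we regard $\Un(W)$ as a subgroup of $\Un(V)$ acting trivially on $W^\perp$.
We use three known theorems.
\begin{enumerate}
\item[(A1)] If $W$ is indefinite at a real place $\sigma$, then $\SU(W)$ is dense in its
adelic points away from $\sigma$ (strong approximation, \cite[Theorem 7.12]{PlR}).
In particular, its congruence subgroups are dense in the compact group $\SU(W\ot_K\C)$.
\item[(A2)] If $\rk W\geq2$, a noncentral normal subgroup of an arithmetic subgroup of
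$\SU(W)$ has finite index (Margulis, \cite[Chapter IV]{Ma}).
\item[(A3)] If $\rk W\geq2$, every arithmetic subgroup of $\SU(W)$ contains a congruence
subgroup.
\end{enumerate}
For (A3), note that $\dim W\geq4$. Hence $\SU(W)$ is perfect and its congruence kernel is
central (Rapinchuk, Tomanov; see \cite[Chapter 9]{PlR}), so this kernel is dual to the
metaplectic kernel. The latter is trivial by the main theorem of \cite{PrR}, because the
real group at $\nu$ is not topologically simply connected.

Given a subgroup $\Gamma\subset\Un(V)$, we call $W\subset V$ \textbf{good} for $\Gamma$ if
$\Gamma$ contains a congruence subgroup of $\SU(W)$. Subspaces and $\Gamma$-translates of
good subspaces are good.

\begin{lemma}\label{normal}
Let $\rk W\geq2$, and let $N\subset\Un(W)$ be normalized by a congruence subgroup $\Lambda$
of $\SU(W)$. If $N$ contains a nonscalar element $g$, then $W$ is good for $N$.
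\end{lemma}

\begin{proof}
For $\lambda\in\Lambda\cap g^{-1}\Lambda g$, the commutator $g\lambda g^{-1}\lambda^{-1}$
lies in $N\cap\Lambda$. By (A1) these commutators are not all scalar. Now apply (A2) and (A3).
\end{proof}

We will also use the following elementary fact.
\begin{enumerate}
\item[(A4)] If $\Lambda$ is a subgroup of a connected topological group $G$, and
$D\subset G$ is open with $\Lambda D=G$, then $\Lambda\cap DD^{-1}$ generates $\Lambda$.
\end{enumerate}

\subsection*{Gluing good subspaces}

The next proof follows Kneser's method of moving a vector alternately by two stabilizers;
compare \cite{Kn,ER}.

\begin{lemma}\label{glue}
Let $W_1,W_2$ be distinct hyperplanes in a space $V$, with $\rk(W_1\cap W_2)\geq2$.
If $W_1$ and $W_2$ are good for $\Gamma$, then so is $V$.
\end{lemma}

\begin{proof}
Write $W_1=a^\perp$, $W_2=b^\perp$ and $U=W_1\cap W_2$. By (A1) there is
$\gamma_0\in\Gamma\cap\SU(W_2)$ such that $x_0=\gamma_0a$ has a nonzero projection $u_0$
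to $U$. Fix a lattice $L\subset V$. Choose a finite set $S\not\ni\nu$ of places of $F$,
containing the other real places, such that for finite $v\notin S$:
\begin{itemize}
\item $v$ is odd and unramified in $K$, and $L_v$ is unimodular and preserved by $\gamma_0$;
\item $a,b,u_0$ lie in $L_v$ and have unit norms, and $a,b$ span a unimodular lattice;
\item the two given congruence subgroups impose no condition at $v$ beyond preserving $L_v$.
\end{itemize}

Call $g\in\SU(V)$ \emph{small} if it is close to $1$ at the places of $S$ and preserves
$L_v$ for all finite $v\notin S$. Small elements of $\SU(W_i)$ lie in $\Gamma$. Call
$x\in V$ \emph{admissible} if $(x,x)=(a,a)$, $x$ is close to $x_0$ at the places of $S$,
and $x\in L_v$ for all finite $v\notin S$. Call such an $x$ \emph{$i$-primitive} if its
projection to $W_i$ is nonzero modulo every prime of $K$ not above $S$. In each step below,
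the closeness in the conclusion can be made as good as we like by requiring enough in the
hypothesis.

\emph{Step 1. If $x,y$ are admissible and $i$-primitive, and $x-y\in W_i$, then a small
element of $\SU(W_i)$ takes $x$ to $y$.}
The projections of $x$ and $y$ to $W_i$ are nonzero and have the same norm. By Witt's
theorem, the elements of $\SU(W_i)$ taking $x$ to $y$ form a coset of
$\SU(W_i\cap x^\perp)$. This group satisfies (A1) at $\nu$, so it is enough to find local
solutions. At $v\in S$ there is one close to $1$, since both projections are close to the
nonzero projection of $x_0$. At finite $v\notin S$, the special unitary group of a
unimodular lattice of dimension at least $3$ is transitive on the primitive vectors of a
given norm.

\emph{Step 2. If $x$ is admissible, then $\gamma x$ is $1$-primitive for some small
$\gamma\in\SU(W_2)$.}
We look for $\gamma$ in $H=\SU(W_2\cap u_0^\perp)$. Then $(\gamma x,u_0)=(x,u_0)\neq0$, so
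primitivity is automatic outside a finite set of places that does not depend on $\gamma$.
By (A1) it is enough to treat one such place $v$. Let $H_v$ be the group of integral points
of $H$ at $v$, and let $\mathfrak p$ be a prime of $K$ above $v$. The vector $x$ is nonzero
modulo $\mathfrak p$, since its norm is a unit. We must avoid the $\gamma\in H_v$ for which
$\gamma x$ lies on the line of $a$ modulo $\mathfrak p$. These form at most one coset of
the stabilizer of that line. The stabilizer has index greater than $2$, because the
projection of $a$ to $W_2\cap u_0^\perp$ has unit norm. There are at most two primes above
$v$, so some $\gamma\in H_v$ avoids the cosets.

\emph{Step 3. If $x$ is admissible, there is an admissible $y$, both $1$-primitive and
$2$-primitive, with $y-x\in W_1$ and $y-x_0\in W_2$.}
The conditions $(y,a)=(x,a)$ and $(y,b)=(x_0,b)$ determine the projection of $y$ to
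$U^\perp$. It is integral outside $S$, and close to that of $x_0$ at $S$. The projection
$u$ of $y$ to $U$ must then have a prescribed norm $c\neq0$, which is integral outside $S$
and close to $(u_0,u_0)$ at $S$. The equation $(u,u)=c$ has a solution close to $u_0$ at
each place of $S$, a solution at $\nu$, and a primitive integral solution at every other
place. By the Hasse--Minkowski theorem and (A1) for $\SU(U)$, it has a global solution that
is close to $u_0$ at $S$, integral outside $S$, and primitive at the finitely many places
outside $S$ dividing $c$. It is automatically primitive at the remaining places.

The vector $x_0$ is $2$-primitive. The three steps therefore show that every admissible
vector is taken to $x_0$ by a small element of $\Gamma$. Now let $g\in\SU(V)$ be
sufficiently small. Then $\gamma_0ga$ is admissible, so $\gamma\gamma_0ga=\gamma_0a$ for a
small $\gamma\in\Gamma$. Thus $\gamma_0^{-1}\gamma\gamma_0g$ is a small element of
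$\SU(W_1)$, and $g\in\Gamma$.

We have found a congruence subgroup $\Lambda$ of $\SU(V)$ such that $\Gamma$ contains every
element of $\Lambda$ that is close to $1$ at the real places other than $\nu$. These
elements generate $\Lambda$. Indeed, apply (A4) to the product of the real groups, with $D$
the product of the group at $\nu$ and small neighborhoods of $1$ at the other places;
$\Lambda D$ is the whole group by (A1).
\end{proof}

If $\rk W\geq1$, the planes of rank $1$ are Zariski dense among the planes in $W$, since
rational planes are dense in the Grassmannian at $\nu$.

\begin{corollary}\label{absorb}
Let $W,W'$ be good subspaces that are not orthogonal, with $\rk W\geq4$ and $\rk W'\geq1$.
Then $W+W'$ is good.
\end{corollary}

\begin{proof}
Let $E$ be maximal among good subspaces with $W\subset E\subset W+W'$, and suppose that
$W'\not\subset E$. Choose a plane $P\subset W'$ of rank $1$ that is neither contained in
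$E$ nor orthogonal to $E$. By (A1), some $g\in\Gamma\cap\SU(P)$ does not preserve $E$.
Pick $y\in gE\setminus E$. The space $U=E\cap P^\perp$ has rank at least $2$, and
$U+Ky\subset gE$ is good. Enlarging $U$ to $E$ one dimension at a time and applying
Lemma \ref{glue}, we find that $E+Ky$ is good. This contradicts maximality.
\end{proof}

\subsection*{Generators of small size}

From now on, $L=\Bur_{41}\cap\OO^{41}$. We identify $L$ with $\OO^{40}$ by the coordinates
$\hat a_1,\ldots,\hat a_{40}$. For $c\in\Z[T^{\pm1}]$, let $\|c\|$ be the sum of the
absolute values of its coefficients. The following proof bounds a diameter by means of a
spectral gap, in the spirit of \cite{BS}.

\begin{lemma}\label{gens}
There is an absolute constant $A_0$ with the following property. For every $e\geq1$ and
all $r$ large in terms of $e$, the group
$$
\Lambda=\{g\in\SU(L):\ g\equiv1 \bmod 8h^e\}
$$
has a symmetric generating set of matrices $1+8h^eZ$ in which each entry of $Z$ is $c(t)$
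for some $c$ with $\|c\|\leq r^{A_0}$.
\end{lemma}

\begin{proof}
The letter $C$ denotes absolute constants, and $C_e$ constants depending on $e$. By
\eqref{eigen}, at each real place $\sigma$ there are coordinates in which the form is
diagonal with entries $\pm1$, such that the change of coordinates and its inverse have norm
at most $r^C$. We measure lengths in these coordinates. Let
$G=\prod_\sigma\SU(p_\sigma,q_\sigma)$, with a Haar measure fixed once and for all on each
of the finitely many possible factors. As a $\Z$-lattice of rank $40d$ in
$\prod_\sigma\C^{40}$, $L$ has covolume at most $r^{Cd}$.

We first show that $\SU(L)\backslash G$ has volume at most $r^{Cd}$. Let $g\in G$. For
$0\neq x\in L$, the norm $(x,x)$ is a nonzero algebraic integer, so $|g^{-1}x|\geq1$. By
Minkowski's second theorem, the $(39d+1)$st successive minimum of $g^{-1}L$ is then at most
$r^C$. Hence $L$ contains a $K$-basis $x_1,\ldots,x_{40}$ with $|g^{-1}x_i|\leq r^C$. There
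are at most $r^{Cd}$ possibilities for its Gram matrix. The lattice $L$ has $40$ generators
and lies between $\bigoplus\OO x_i$ and its dual, which differ by index at most $r^{Cd}$.
So there are at most $r^{Cd}$ possibilities for $L$ in this basis. Two bases with the same
data differ by an element of $\Un(L)$, whose determinant is one of at most $2r$ roots of
unity.

Thus $G$ splits into at most $r^{Cd}$ classes such that, for $g,g'$ in the same class, some
$\lambda\in\SU(L)$ takes the basis $(x_i)$ chosen for $g$ to the basis $(x_i')$ chosen for
$g'$. The element $k=g'^{-1}\lambda g$ takes $g^{-1}x_i$ to $g'^{-1}x_i'$. By Cramer's rule,
$\|k_\sigma\|\leq r^C|\sigma(\Delta)|^{-1/2}$, where $\Delta$ is the Gram determinant. Since
$\Delta$ is a nonzero algebraic integer, $\prod_\sigma\|k_\sigma\|\leq r^{Cd}$. A fixed
negative power of the norm is integrable on each factor, so the set of such $k$ has volume
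at most $r^{Cd}$. This proves the volume bound.

Let $\delta>0$ be a small absolute constant, and let
$$
\Omega=\{k\in G:\ \|k_\sigma^{\pm1}-1\|<\delta\,|\sigma(h)/2|^e\text{ for all }\sigma\}.
$$
An element of $\Lambda$ conjugate into $\Omega^2$ has characteristic polynomial
$(X-1)^{40}$ by integrality, and so is trivial by definiteness. Therefore each $g\Omega$
injects into $\Lambda\backslash G$. Since $\prod_\sigma|\sigma(h)|\geq1$, the volume of
$\Omega$ is at least $C_e^{-d}$. Also $[\SU(L):\Lambda]\leq C_e^d$. For large $r$ it follows
that the sets $g\Omega$ have the same measure $\mu\geq r^{-Cd}$ in the probability space
$\Lambda\backslash G$.

For $\sigma\in\Sigma$ the factor $G_\sigma$ has property (T) \cite{BHV}. By (A1), it has no
nonzero invariant vector in the space $L^2_0(\Lambda\backslash G)$ of functions of mean
zero. So a compactly supported symmetric probability measure $m_\sigma$ on $G_\sigma$,
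depending only on the signature, acts on this space with norm at most $1/2$. The product
$m=\prod_{\sigma\in\Sigma}m_\sigma^{*j}$ acts with norm at most $2^{-jd/5}$, which is less
than $\mu$ for some $j\leq C\log r$. Hence
$\langle m\cdot1_\Omega,1_{g\Omega}\rangle>0$ for every $g$. In other words, $G=\Lambda D$
with $D=\Omega\cdot\mathrm{supp}(m)\cdot\Omega$.

By (A4), the elements $g\in\Lambda\cap DD^{-1}$ generate $\Lambda$. They satisfy
$\|g_\sigma-1\|\leq C|\sigma(h)|^e$ for $\sigma\notin\Sigma$. For $\sigma\in\Sigma$ they
satisfy $\|g_\sigma\|\leq r^C$, and there $|\sigma(h)|\geq1$. So every entry $z\in\OO$ of
$Z=(g-1)/8h^e$ has all conjugates bounded by $r^C$.

Finally, let $c_0\in\R[T]/(T^r-1)$ take the conjugates of $z$ as its values at the primitive
$r$th roots of unity, and vanish at the other $r$th roots. Its coefficients are bounded by
$r^C$. An integral polynomial $c$ with $c(t)=z$ differs from $c_0$ by a real combination of
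the polynomials $T^a\sum_{i<p}T^{ir/p}$, where $p$ is a prime dividing $r$ and
$0\leq a<r/p$. These vanish at $t$. After subtracting integer multiples of them from $c$, we
have $\|c\|\leq r(r^C+r)$.
\end{proof}

\section{The Burau summand}\label{burau}

This section is devoted to the first step of the proof.

\begin{proposition}\label{base}
There is an absolute constant $C$ such that, if $r$ is large and
$Cr^{9/10}\leq k\leq r-1$, then $\Bur_k$ is good for the image of $\B_k$ in $\Un(\Bur_k)$.
\end{proposition}

We will realize the generators of Lemma \ref{gens} by braids, on a diagonal copy of
$\Bur_{41}$. The method is that of the Conway--Parker theorem on braid orbits
\cite[Appendix]{FV}, applied to an Alexander quandle, whose associated group was described
by Clauwens \cite{Cl}. The work lies in using fewer than $r$ strands.

\subsection*{Words and their cost}

For an $\OO$-module $Q$, let $S$ be the monoid generated by \textbf{letters} $[a]$,
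$a\in Q$, with the relations
$$
[a][b]=[b][ta+hb].
$$
Two words of length $n$ are equal in $S$ exactly when they lie in one orbit of the Burau
action on $Q^n$. Automorphisms of $Q$, such as multiplication by $t$, act on $S$. With
$z=[0]$ we have
\begin{equation}\label{zero}
[a]z=z[ta]=[-t^{-1}ha][a],\qquad z[a]=[a][ha].
\end{equation}
Write $u\preceq u'$ if $u'\in uS$. A letter can be moved to the right without changing the
letters it passes. So deleting letters from a word makes it smaller for $\preceq$, and
$\preceq$ is compatible with products.

A word $u=[a_1]\cdots[a_n]$ is \textbf{balanced} if $\sum\hat a_i=0$. In that case
$[a]u=u[t^na]$ for all $a$. In particular, balanced words commute with $z$, and
$uz=z(tu)=t(uz)$. For example, the word
$$
B(y)=[y][-ty]z
$$
is balanced. Since $[y][-ty]=[-ty][t^2y]$, we have $B(\pm t^jy)=B(y)$ for all $j$.

\begin{lemma}\label{copy}
For $y\in Q$ and $m\geq1$ we have $B(h^2y)^m\preceq z^{2m}[y]z^{5m}$.
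\end{lemma}

\begin{proof}
By \eqref{zero},
$$
z[a][a]z=[a][ha][-t^{-1}ha][a],\qquad [ha][-t^{-1}ha]z^3=[ha]z^2[-tha]z.
$$
Hence $B(ha)\preceq z[a][a]z^4$. Now $z^{2m}[y]z^{5m}=[y][hy]^{2m}z^{5m}$. Moving zeros to
the left turns $[hy]^{2m}z^{5m}$ into a product of $m$ words $z[a][a]z^4$, each with $a$ of
the form $t^jhy$.
\end{proof}

We now take $Q=\Hom_\OO(L,\OO)$. The $41$ coordinate functions on $L$ form a balanced word
$f=[a_1]\cdots[a_{41}]$. The elements $q_i=\hat a_i$, $i\leq40$, are a basis of $Q$, and
$\hat a_{41}=-\sum q_i$. Viewing elements of $Q$ as column vectors, \eqref{form} defines
$\Phi(u)\in\Mat_{40}(K)$ for every word $u$. Put
$$
\Theta=fz,\qquad \cost(u)=\inf\{M:\ u\preceq\Theta^M\},\qquad \cost(a)=\cost([a]).
$$
Cost is subadditive, and it is invariant under $t$ because $t\Theta=\Theta$. The letters of
$\Theta$ have cost at most $1$. Moving a zero to the right through a word gives
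\begin{equation}\label{sum}
\cost\Bigl(h\sum_{i=1}^m t^{m-i}y_i\Bigr)\leq1+\cost([y_1]\cdots[y_m]).
\end{equation}
Since $[\pm t^jh^2y]\preceq B(h^2y)$, Lemma \ref{copy} and \eqref{sum} give
\begin{equation}\label{mult}
\cost(h^3c(t)y)\leq\cost(y)+8\|c\|\qquad(0\neq c\in\Z[T^{\pm1}]).
\end{equation}

Let $Q(D,H)$ be the set of vectors $\sum c_i(t)q_i$, where each $c_i\in\Z[T^{\pm1}]$ has
exponents in $[-D,D]$ and $\|c_i\|\leq H$. Put $\ell=\lceil r^{1/10}\rceil$. Implied
constants below never depend on $r$.

\begin{lemma}\label{crude}
Fix integers $A\geq1$ and $e\geq30A+4$. For $D\geq1$ and $y\in Q(D,r^A)$ we have
$\cost(h^ey)=O(D\ell)$.
\end{lemma}

\begin{proof}
Expand the coefficients in base $\ell$. This writes $y$ as a sum of $O(D)$ terms, each the
product of some $q_i$ and $10A+1$ Laurent polynomials of norm at most $\ell$. By
\eqref{mult}, $h^{30A+3}$ times such a term has cost $O(\ell)$. Now apply \eqref{sum}.
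\end{proof}

For $D$ of order $r$ this bound is too weak. We improve it in Lemma \ref{fine}.

\subsection*{Exchanging words}

We now allow inverse letters. A \textbf{derivation} is a sequence of words, each obtained
from the previous one by applying a defining relation to two adjacent positive letters, or
by inserting or deleting a pair $[a]^{\pm1}[a]^{\mp1}$. Its \textbf{width} is the largest
total cost of the inverted letters in any one of its words. For $u,u'\in S$, write
$u\equiv_Nu'$ if $u\Theta^N=u'\Theta^N$. This relation is compatible with products, because
$\Theta$ is balanced.

\begin{lemma}\label{width}
If positive words $u,u'$ are joined by a derivation of width at most $N$, then
$u\equiv_Nu'$.
\end{lemma}

\begin{proof}
Let $\varphi$ be multiplication by $t^{42}$, so that $s\Theta=\Theta\varphi(s)$ for $s\in S$
and $\varphi(\Theta)=\Theta$. Form the semidirect product of $S$ with the free monoid on a
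symbol $\xi$, where $\xi s=\varphi(s)\xi$. The element $\Theta\xi$ is central. If $a$ has
cost $j$, choose $s_a$ with $[a]s_a=\Theta^j$. Passing through $[a]$ does not change $a$,
and passing through $\Theta^j$ changes it to $\varphi^j(a)$. Therefore
$\Theta^j=[a]s_a=s_a[\varphi^j(a)]$.

Substitute $s_a\xi^j$ for $[a]^{-1}$. Both $[a][a]^{-1}$ and $[a]^{-1}[a]$ become
$(\Theta\xi)^j$. To a word whose inverted letters have total cost $j$, assign the result of
this substitution times $(\Theta\xi)^{N-j}$. This element is constant along the derivation.
So $u\Theta^N\xi^N=u'\Theta^N\xi^N$.
\end{proof}

\begin{lemma}\label{exchange}
Let $\eps\neq0$ be the value at $t$ of a fixed integral polynomial, and put
$\eta=2h\eps\bar\eps$. There is a constant $C$, depending only on this polynomial, with the
following property.

Let $u=[a_1]\cdots[a_n]$ be $f$ or $z^n$, and let $D,H,M\geq1$. Let $u'$ and $u''$ be
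balanced words of length $n$, with letters $a_i'$ and $a_i''$, such that
$$
\Phi(u')=\Phi(u''),\qquad \hat a_i'-\hat a_i,\ \hat a_i''-\hat a_i\in\eta\,Q(D,H).
$$
If every element of $\eps\,Q(CD,Cn^3H^2)$ has cost at most $M$, then $u'\equiv_Nu''$ for
$N\geq Cn^2M$.
\end{lemma}

\begin{proof}
We compute in the group with the same presentation as $S$, and keep track of the width. Put
$$
\tau(a)=z^{-1}[a],\qquad \omega(a,b)=\tau(a)^{-1}\tau(b)^{-1}\tau(a)\tau(b).
$$
Then $z^{-1}[a]z=[ta]$ and $\tau(b)^{-1}[a]\tau(b)=[a+hb]$. So a product
$\prod\tau(y_j)^{\pm1}$ with $\sum\pm y_j=0$ is central. It follows that:
\begin{enumerate}
\item[(R1)] $\omega(a,b)=\omega(b,a)^{-1}=\omega(ta,tb)$, and this element is central;
\item[(R2)] if $\sum\pm y_j=0$, then $\prod\omega(y_j,b)^{\pm1}=1$;
\item[(R3)] $\tau(a+hb)=\tau(hb)\tau(a)\omega(a,b)$.
\end{enumerate}
Here (R3) is the identity $\tau(b)^{-1}\tau(a)\tau(b)=[hb]^{-1}[a+hb]$. Moving a positive
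letter through $[b]^{\pm1}$ requires no inverse other than $[b]^{-1}$. Hence each of these
rules, with a bounded number of terms in (R2), can be derived by inverting only $z$ and the
letters in its statement, a bounded number at a time.

The rules give
\begin{equation}\label{transfer}
\omega\bigl(a,c(t)b\bigr)=\omega\bigl(\overline{c(t)}\,a,b\bigr).
\end{equation}
We apply this by transferring one monomial of $c$ at a time. Only a bounded number of
symbols $\omega$ are then present at once, and their arguments involve only partial sums of
$c$ and powers of $t$ up to its degree.

We have $u'=z^n\prod\tau(\hat a_i+hy_i)$, where $y_i\in2\eps\bar\eps\,Q(D,H)$ and
$\sum y_i=0$. Expand each factor by (R3), move the $\tau(hy_i)$ to the right, and merge them
by (R3) into $\tau(0)=1$. This writes $u'$ as $u$ times $O(n^2)$ symbols
$\omega(a,b)^{\pm1}$. In each of them, $b$ is $y_i$ or $hy_i$, and $a$ is some $\hat a_j$ or
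$h(y_{i+1}+\cdots+y_n)$. Doing the same for $u''$, we get $u'=u''\Pi$, where $\Pi$ is a
product of $O(n^2)$ such symbols.

Symbols with $a=0$ are trivial. If $u=f$, we eliminate $\hat a_{41}$ by (R2). We then use
$\omega(q_j,\bar\eps b)=\omega(\eps q_j,b)$, which follows from (R1) and (R2) on expanding
$\eps$ into a bounded number of monomials. Every symbol now has the form
$\omega(\eps a,2\eps b)^{\pm1}$, with $a\in Q(O(D),O(nH))$ and $b\in Q(O(D),O(H))$.
Expanding in the basis, applying \eqref{transfer}, and merging, we obtain
$$
\Pi=\prod_{i\leq j}\omega(2\eps c_{ij}q_i,\eps q_j),\qquad c_{ij}q_i\in Q(O(D),O(n^3H^2)).
$$

To identify the $c_{ij}$, give $Q\times\Mat_{40}(K)$ the group law
$$
(p,m)(p',m')=(p+p',\,m+m'+pp'^*),
$$
and adjoin an element $z$ with $z^{-1}(p,m)z=(tp,m)$. Using $h=-t\bar h$, one checks that
$[a]\mapsto z\cdot(a,aa^*/\bar h)$ respects the defining relations. This homomorphism takes
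a balanced word $w$ of length $n$ to $z^n(0,\Phi(w))$, and takes $\omega(a,b)$ to
$(0,ab^*-ba^*)$. Since $\Phi(u')=\Phi(u'')$, the image of $\Pi$ is trivial. Thus $c_{ij}=0$
for $i<j$, and each $c_{ii}$ is real. By \eqref{transfer} and (R1),
$\omega(\eps c_{ii}q_i,\eps q_i)$ equals its own inverse. Its square
$\omega(2\eps c_{ii}q_i,\eps q_i)$ is therefore trivial, and $\Pi=1$.

At each stage there were $O(n^2)$ inverted letters. Each was of the form $t^j\hat a_i$, or
lay in $\eps\,Q(CD,Cn^3H^2)$, or was $a+hb$ with $a,b$ of these two kinds. All of these have
cost at most $2M$, since $[t^{-1}a][b]=[b][a+hb]$. Now apply Lemma \ref{width}.
\end{proof}

\begin{lemma}\label{fine}
For every integer $A\geq1$ there is an $e$ such that $\cost(2h^ey)=O(r^{9/10})$ for all
large $r$, all $D$, and all $y\in Q(D,r^A)$.
\end{lemma}

\begin{proof}
First let $c\in\Z[T]$ have degree less than $\ell^2$ and $\|c\|\leq r^A$. We complete
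$c\bar c$ to a constant by adding a few norms; here $\bar T=T^{-1}$. Write
$$
c\bar c=\text{constant}+\sum_{j=0}^{\ell-1}\bigl(T^{j\ell}p_j+T^{-j\ell}\bar p_j\bigr),
$$
where the $p_j$ have exponents in $[1,\ell]$. Adding the norms of the $\ell$ polynomials
$1-T^{j\ell}p_j$ leaves a constant plus $\sum p_j\bar p_j$, which has the form
$n_0+\sum_{0<a<\ell}n_a(T^a+T^{-a})$. Adding the norms of the polynomials $1-n_aT^a$ then
leaves a positive integer. By the four squares theorem,
$$
\sum_{j=1}^{2\ell}c_j\bar c_j=m_1^2+m_2^2+m_3^2+m_4^2,\qquad c_1=c,\quad m_j\in\Z.
$$
The $c_j$ have degree at most $\ell^2$, and $\|c_j\|,|m_j|\leq r^{4A+1}$.

Put $A'=8A+3$, $e'=30A'+4$, $\eps=h^{e'}$ and $\eta=2h\eps\bar\eps$. For a basis vector
$q_i$, the balanced words
$$
u'=\prod_{j=1}^{2\ell}B(\eta c_j(t)q_i),\qquad
u''=\prod_{j=1}^4B(\eta m_jq_i)\cdot z^{6\ell-12}
$$
have length $6\ell$. They satisfy $\Phi(u')=\Phi(u'')$, because $\Phi$ is additive on
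balanced words and $\Phi(B(y))$ is a fixed multiple of $yy^*$. Apply Lemma \ref{exchange}
with $u=z^{6\ell}$, $D=O(\ell^2)$ and $H=r^{4A+1}$. By Lemma \ref{crude} for $A'$, we may
take $M=O(\ell^3)$. So $u'\equiv_Nu''$, with $N=O(\ell^5)$ independent of $c$. Moreover,
$\cost(u'')=O(\ell)$ by Lemmas \ref{copy} and \ref{crude}.

Now let $y\in Q(D,r^A)$. Since $t^r=1$, we can write $y=\sum_{s=1}^mt^{k_s}y_s$ with
$m=O(r/\ell^2)$, where each $y_s$ has the form $c(t)q_i$ just considered. Let $u_s',u_s''$
be the corresponding words. Then
$$
\prod_sB(\eta y_s)\ \preceq\ u_1'\cdots u_m'\Theta^N=u_1''\cdots u_m''\Theta^N.
$$
The same factor $\Theta^N$ serves for every $s$, so the right side has cost
$O(m\ell+\ell^5)=O(r^{9/10})$. We have $[t^j\eta y_s]\preceq B(\eta y_s)$ for every $j$.
Hence \eqref{sum} gives $\cost(h\eta y)=O(r^{9/10})$. Since $h\eta$ is $2h^{2e'+2}$ times
$\pm t^{-e'}$, we may take $e=2e'+2$.
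\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
We may assume that $A_0$ in Lemma \ref{gens} is an integer. Let $e$ be given by Lemma
\ref{fine} for $A=2A_0+1$, and put $\eps=2h^e$. Then $\eta=2h\eps\bar\eps$ is $8h^{2e+1}$
times $\pm t^{-e}$. Let $\Lambda\subset\SU(L)$ be the principal congruence subgroup of this
level, and let $g$ be one of the generators given by Lemma \ref{gens}. It acts on $Q$ by
composition, and we write $u^g$ for the action on words.

Since $g$ is unitary, $\Phi(f^g)=\Phi(f)$. Lemma \ref{exchange}, with $u=u''=f$ and
$u'=f^g$, gives $\Theta^g\equiv_N\Theta$, where $N=O(r^{9/10})$ does not depend on $g$.
Hence $(\Theta^g)^N\Theta^N=\Theta^{2N}$. The same holds for $g^{-1}$, and applying $g$ to
that identity gives $\Theta^N(\Theta^g)^N=(\Theta^g)^{2N}$. The words $\Theta$ and
$\Theta^g$ commute, being balanced and $t$-invariant. With $m=2N$ we conclude that
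$$
(\Theta^g)^m=\Theta^m.
$$
Let $\iota:\Bur_{41}\to\Bur_{42m}$ be the map $w\mapsto(w,0,w,0,\ldots,w,0)$, which
multiplies the form by $m$. The last identity says that some braid $\gamma\in\B_{42m}$
satisfies $\gamma\iota=\iota g$. Thus every element of $\Lambda$, regarded as a congruence
subgroup of $\SU(W)$ for $W=\iota(\Bur_{41})$, is the restriction to $W$ of a braid in
$\B_{42m}$.

These braids need not be trivial on $W^\perp$, so we use them to conjugate a reflection.
Let $46m+2\leq k\leq r-1$, let $\Gamma$ be the image of $\B_k$ in $\Un(\Bur_k)$, and let
$w=(h^2,-th^2,0,\ldots,0)\in\Bur_{41}$. Lemma \ref{copy} for the module $\OO$ gives
$$
\iota(w)=B(h^2)^mz^{39m}\ \preceq\ z^{2m}[1][-t]z^{k-2m-2}.
$$
The right side is a root. So $\Gamma$ contains a reflection $\rho$ in a vector
$v=\iota(w)+b$, where $b\in\Bur_k$ has its first $42m$ coordinates zero. The vector $b$ is
orthogonal to $W$ and is fixed by $\B_{42m}$. Hence $\lambda v$ lies in the braid orbit of
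$v$ for each $\lambda\in\Lambda\subset\SU(W)$, and $\lambda\rho\lambda^{-1}\in\Gamma$. These
conjugates generate a subgroup of $\Gamma$ that is normal in $\langle\Lambda,\rho\rangle$.

By Corollary \ref{absorb}, $W+Kv=W+\rho W$ is good for $\langle\Lambda,\rho\rangle$. By
Lemma \ref{normal}, it is then good for $\Gamma$. Let $E$ be a maximal subspace containing
it that is good for $\Gamma$. Each $\beta_i$ is a reflection, so $\beta_iE$ is not
orthogonal to $E$, and Corollary \ref{absorb} shows that $\beta_iE=E$. By irreducibility,
$E=\Bur_k$.
\end{proof}

\section{The image of $\B_n$}\label{mt}

Let $\Gamma_n\subset\Un(V_n)$ be the image of $\B_n$ in the Jones representation.

\begin{theorem}\label{main}
There is an integer $r_0$ such that, for all $r\geq r_0$ and $n\geq2r$, the group
$\Gamma_n$ has finite index in $\prod_x\Un(L_n^x)$. More precisely, it contains a product
$\prod_x\Lambda_x$, where $\Lambda_x$ is a congruence subgroup of $\SU(V_n^x)$.
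\end{theorem}

We must show that every nonzero $V_n^x$ is good for $\Gamma_n$. This requires the congruence
subgroup to act trivially on the other summands. We need two lemmas.

\subsection*{Isolating the Burau summand}

Put $k=r-1$ if $r$ is odd, and $k=r/2$ if $r$ is even.

\begin{lemma}\label{isolate}
Some braid in $\B_k$ is nonscalar on $V_k^{k-1}$ and trivial on $V_k^x$ for all
$x\neq k-1$.
\end{lemma}

\begin{proof}
Let $H$ be generated by $J=J_{k-1}$ and $\beta=\beta_{k-1}$. Under $H$, the space $V_k$
splits into lines and planes. Each plane is spanned by two paths $p_\pm$ with
$x_{k-2}=x_k=x$, and we call $x$ its \emph{type}. Planes of type $x$ lie in $V_k^x$. The
types satisfy $2\leq x\leq k-1$ and $x\equiv k-1\bmod 2$, and there is exactly one plane $P$
of type $k-1$. By (J2) and (J3), on a plane of type $x$ the eigenvalue ratios of $J$ and
$\beta$ are $t^x$ and $-t$, and
\begin{equation}\label{tracezero}
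\tr(J\beta)=0.
\end{equation}

Put $Y=\beta^2$ if $r$ is odd, and $Y=\beta$ if $r$ is even. In both cases the eigenvalue
ratio of $Y$ is $\zeta=t^{1-k}$, a root of unity of order $m\geq r/2$. On every plane, $JY$
has finite projective order. For even $r$ this follows from \eqref{tracezero}, and for odd
$r$ from (J3), since $J\beta^2$ is conjugate to $J_k$.

We use the following observation. Let $X_1,X_2$ be $2\times2$ matrices with fixed ordered
pairs of eigenlines, and with eigenvalues $e^{\pm i\theta_1}$ and $e^{\pm i\theta_2}$. Then
\begin{equation}\label{cosine}
\tfrac12\tr(X_1X_2)=\cos\theta_1\cos\theta_2+\kappa\sin\theta_1\sin\theta_2,
\end{equation}
where $\kappa$ depends only on the eigenlines. \emph{This expression is symmetric in
$\theta_1$ and $\theta_2$.}

Fix a type $x<k-1$. We claim that some element of $H$ is scalar on all planes of type $x$
but not on $P$. Since $t^2$ is a power of $\zeta$, we can write $t^x=\zeta^b$. The range and
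parity of $x$ give $x\not\equiv\pm(k-1)\bmod r$, so $b\not\equiv\pm1\bmod m$. If
$\gcd(b,m)>1$, then $J^{m/\gcd(b,m)}$ proves the claim.

Otherwise choose $a$ with $ab\equiv1\bmod m$. On a plane of type $x$, the eigenvalue ratios
of $J^a$ and $Y^b$ are $\zeta$ and $\zeta^b$. These are the ratios of $J$ and $Y$,
interchanged. By \eqref{cosine}, $J^aY^b$ has the same finite projective order as $JY$ on
such a plane. It remains to see that it has infinite projective order on $P$.

Apply a Galois automorphism taking $\zeta$ to $e^{2i\theta}$, where $\theta=\pi/m$, and
rescale the matrices on $P$ to have determinant $1$. Then $J$ and $Y$ have eigenvalues
$e^{\pm i\theta}$. The eigenvalues of $\beta$ are $e^{\pm i\theta}$ for even $r$, and
$e^{\pm i\theta/2}$ for odd $r$, since $-t$ goes to $e^{\pi i/r}$ in that case. So
\eqref{tracezero} and \eqref{cosine} give $|\kappa|\geq\cot^2\theta$. Neither $a$ nor $b$ is
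$0$ or $\pm1$ modulo $m$. Therefore
$$
\tfrac12|\tr(J^aY^b)|\ \geq\ \cot^2\theta\,\sin^22\theta-1\ =\ 4\cos^4\theta-1\ >\ 1.
$$
Thus $J^aY^b$ has infinite projective order on $P$, and a power of it proves the claim.

On $P$, the elements $J$ and $\beta$ give rotations of order greater than $5$ about
different axes, so $H$ has dense image in $\mathrm{PU}(P\ot\C)=\SO(3)$. Let $N_x$ be the
normal subgroup of $H$ acting by scalars on the planes of type $x$. For $x<k-1$ its image in
$\SO(3)$ is nontrivial, hence dense. If two normal subgroups have dense image, then so does
their intersection, which contains their commutator. So $N=\bigcap_{x<k-1}N_x$ and $[N,N]$
have dense image. The group $[N,N]$ acts trivially on all the lines and on all the planes
other than $P$.
\end{proof}

\subsection*{Adding a strand}

\begin{lemma}\label{step}
Suppose that $V_n^x$ is good for $\Gamma_n$ and has rank at least $10$. If $y=x\pm1$ and
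$1\leq y\leq r-1$, then $V_{n+1}^y$ is good for $\Gamma_{n+1}$ and has rank at least $10$.
\end{lemma}

\begin{proof}
Put $W=V_n^x$, and let $W^y$ be its copy in $V_{n+1}^y$. The form on $W^y$ is a multiple of
that on $W$, which gives the statement about rank. Since $\dim W>1$, we have $x\leq n-1$,
and so $W$ contains a path with $x_{n-1}=y$.

We first show that $V_{n+1}^y$ is good for the image of $\B_{n+1}$ in $\Un(V_{n+1}^y)$. The
subspace $W^y$ is good, because the given congruence subgroup acts trivially on the other
summands of $V_n$. Suppose that $W^y\neq V_{n+1}^y$. Then $2\leq y\leq r-2$, and the
orthogonal complement of $W^y$ is an irreducible $\B_n$-module. By (J2), $\beta_nW^y$ is
neither contained in $W^y$ nor orthogonal to it. By Corollary \ref{absorb}, the space
$W^y+\beta_nW^y$ is good, and so is the sum of its $\B_n$-translates. This sum is
$V_{n+1}^y$.

By Lemma \ref{normal}, it now suffices to find a braid that is nonscalar on $V_{n+1}^y$ and
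trivial on the other summands of $V_{n+1}$. If $x=1$ or $r-1$, any nonscalar element of
$\Gamma_n\cap\SU(W)$ will do. Otherwise let $y'=2x-y$, and decompose $W=W_y\oplus W_{y'}$
according to the value of $x_{n-1}$. Both summands are nonzero.

Let $D_y$ be the operator on $W\cong W^y$ given by $\beta_n$ followed by orthogonal
projection to $W^y$, and define $D_{y'}$ in the same way. By (J2), $D_y$ is the identity on
$W_{y'}$, and on $W_y$ it is a scalar of absolute value $|h|/|1-t^y|$. This value is at most
$1$, with equality only for $y=1$ or $r-1$. The same holds with $y$ and $y'$ interchanged.
So $D_y$ and $D_{y'}$ are invertible and, since $r>4$, not proportional.

Choose a plane $P'\subset W$ of rank $1$ with $D_yP'\neq D_{y'}P'$. Then choose a plane
$P\subset W$ of rank $1$ that is orthogonal to $D_{y'}P'$ but not to $D_yP'$. The copies of
$P$ and $\beta_nP'$ are orthogonal in $V_{n+1}^{y'}$, but not in $V_{n+1}^y$. For
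$g\in\Gamma_n\cap\SU(P)$ and $g'\in\Gamma_n\cap\SU(P')$, the commutator
$$
[\,g,\ \beta_ng'\beta_n^{-1}\,]
$$
is therefore trivial on every summand except $V_{n+1}^y$. The special unitary groups of two
nonorthogonal planes do not commute, so by (A1) some such commutator is nontrivial on
$V_{n+1}^y$. It fixes a subspace of codimension at most $4$ pointwise, so it is not scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For large $r$, the integer $k$ of Lemma \ref{isolate} lies in the range of Proposition
\ref{base}. The braids that are trivial on all $V_k^x$ with $x\neq k-1$ form a normal
subgroup of $\B_k$. By Proposition \ref{base} and Lemmas \ref{isolate} and \ref{normal},
$V_k^{k-1}$ is good for $\Gamma_k$. It contains $\Bur_{41}$, so its rank is at least $10$.

If $n\geq2r$ and $V_n^x\neq0$, there is a walk of length $n-k$ from $k-1$ to $x$ in
$\{1,\ldots,r-1\}$ with steps $\pm1$. Applying Lemma \ref{step} along this walk shows that
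$V_n^x$ is good for $\Gamma_n$. Finally, $\SU(L_n^x)$ has finite index in $\Un(L_n^x)$,
because the determinants are roots of unity by Kronecker's theorem.
\end{proof}

In the two corollaries, $r\geq r_0$ and $n\geq2r$.

\begin{corollary}\label{gates}
Let $W\subset V_n^x$ be a $K$-subspace that is indefinite at some real place. The braids
acting trivially on $W^\perp\subset V_n$, with determinant $1$ on $W$, give a dense subgroup
of $\SU(W\ot\C)$.
\end{corollary}

\begin{proof}
The subspace $W$ is good for $\Gamma_n$, so (A1) applies.
\end{proof}

For $n=4m$, this applies to the usual space of $m$ qubits, $(V_4^1)^{\ot m}\subset V_n^1$.
Indeed, $V_4^1$ restricts to $\Bur_3$, which is indefinite at the places with $\theta>1/3$.
So braids that preserve the computational space exactly are already universal on it. For
the problem of leakage-free entangling gates, see \cite{CTVWW}.

\begin{corollary}\label{kernel}
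Let $R$ be the group of braids acting by a scalar on each $V_n^x$. Then $R$ is the normal
closure of finitely many braids, and the powers of Dehn twists that lie in $R$ generate a
subgroup $R_0$ of infinite index in $R$.
\end{corollary}

\begin{proof}
The group $\B_n/R$ is a quotient of the arithmetic group $\Gamma_n$ by a finite subgroup. So
it is finitely presented, and by (A2) its subgroups of finite index have finite
abelianization. A Dehn twist around $j$ strands is conjugate to $J_2\cdots J_j$. For
$2\leq j<n$, (J3) shows that it has two eigenvalues with ratio $t^2$ or $t^3$ on a single
summand. Hence its $m$th power lies in $R$ only if $r'=r/\gcd(r,6)$ divides $m$. Forgetting
all but three strands and dividing by the center now maps $\PP_n/R_0$ onto the hyperbolic
triangle group of type $(r',r',r')$. That group has a subgroup of finite index with infinite
abelianization, so $R/R_0$ cannot be finite.
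\end{proof}

\section{Questions}\label{questions}

We close with some problems that the method does not settle.

\begin{enumerate}
\item For which $r$ does Theorem \ref{main} hold when $n$ is large? The image is finite for
$r=3,4,6$. The Fibonacci case $r=5$ is the most interesting of the rest. There the Burau
summand exists only up to four strands, so a different starting point would be needed.

\item What is $\Gamma_n$ exactly? Since it contains a congruence subgroup, it is determined
by its reduction modulo a single ideal of $\OO$. Which ideal is needed?

\item Is there an analogue for closed surfaces, as asked in \cite{Fu}? The proof of Lemma
\ref{isolate} uses two marked points with the standard label, whose fusion with any other
label produces spaces of dimension at most two.

\item Let $X$ be a simple object of a unitary braided fusion category. Is the image of
$\B_n$ on $X^{\ot n}$ either finite or an infinite arithmetic group for all large $n$?
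Twisted doubles fall on the first side by \cite{ERW}, and the standard object of $\SU(2)$ at
large level falls on the second by Theorem \ref{main}.
\end{enumerate}

\end{document}
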